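\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\Rinf{R_{\infty}}
\newcommand\ph{\varphi}
\newcommand\ep{\varepsilon}
\newcommand\RR{\mathcal R}
\newcommand\LL{\mathcal L}
\newcommand\Ab{\mathcal A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Solvability is not a quasi-isometry invariant]{Virtual solvability is not a quasi-isometry invariant of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented solvable group which has the same Cayley graph as a group that is not virtually solvable. This answers a question of Farb and Mosher. The main step is to produce a finitely presented solvable group which acts $2$-transitively on an infinite set, with finitely presented point stabilizer. We then show that our groups, like the solvable Baumslag-Solitar groups, have property $\Rinf$.
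\end{abstract}

\maketitle

\section{Introduction}

Gromov's polynomial growth theorem \cite{g} implies that a finitely generated group quasi-isometric to a nilpotent group is virtually nilpotent. Much of the later work on the large-scale geometry of solvable groups asks how far this conclusion extends.

In 1999, B. Farb and L. Mosher \cite{fm1} proved that a group quasi-isometric to the Baumslag-Solitar group $BS(1,m)$ is, modulo a finite normal subgroup, commensurable with it. J. Taback and K. Whyte \cite{twh} obtained a rigidity theorem for the higher rank analogues $\Gamma(S)$ of these groups. J. Taback and P. Wong \cite{two} used this geometry to show that every group quasi-isometric to $\Gamma(S)$ has property $\Rinf$, so that each of its automorphisms has infinitely many twisted conjugacy classes. Lattices in Sol were shown to be rigid by A. Eskin, D. Fisher and K. Whyte \cite{efw}, and the recent preprint \cite{o} proves that the class of virtually polycyclic groups is closed under quasi-isometry. All of these groups are finitely presented.

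In 2000, A. Erschler (Dyubina) \cite{d} showed that virtual solvability is not a quasi-isometry invariant of finitely generated groups. Her examples are wreath products, and by a theorem of G. Baumslag \cite{b1} they are not finitely presented. Farb and Mosher \cite{fm2} then posed the following question. Is there a finitely presented group which is quasi-isometric to a solvable group but is not virtually solvable? As far as we know, it has remained open.

The closest earlier work is that of Y. Cornulier \cite{c}. He showed that a permutational wreath product of finitely presented groups is finitely presented when the action has finitely generated stabilizers and finitely many orbits on pairs. Combining this with Erschler's argument, he obtained quasi-isometric finitely presented groups of which one is torsion-free and the other has an infinite torsion subgroup. To treat solvability in the same way, one needs such an action of a finitely presented \emph{solvable} group on an infinite set.

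In this paper, we construct such an action and so answer the question of Farb and Mosher. We find a field $K$ of characteristic zero and a finitely presented solvable group $Q=K\rtimes H$ which acts $2$-transitively on $K$, where $H$ is finitely presented (Theorem \ref{thm:fp}). The groups $\Z_{60}\wr_K Q$ and $\mathrm{Alt}(5)\wr_K Q$ are then finitely presented and have a common Cayley graph. The first is solvable and the second is not virtually solvable (Theorem \ref{thm:main}). We also show that both have property $\Rinf$. Our solvable example has derived length at most seven and is not residually finite, and we do not settle the question for metabelian or linear groups.

The group $H$ is generated by multiplications together with a solvable group $S$ of automorphisms of $K$. To make $K^\times$ a finitely generated $S$-module, we impose one difference equation for each nonzero element. Sections \ref{sec:rings} to \ref{sec:field} show that this can be done consistently and effectively. In Section \ref{sec:fp} we derive all of these equations from finitely many. The use of a machine for this purpose goes back to G. Higman \cite{h} and, in solvable groups, to O. Kharlampovich \cite{k}. Here the machine lies inside the field whose equations it lists, and we resolve this circularity with Kleene's recursion theorem.

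\section{Background on quasi-isometries and twisted conjugacy}

All actions are on the right, and $a^g=g^{-1}ag$. If $Q$ acts transitively on a set $K$, we write $L\wr_K Q=(\bigoplus_K L)\rtimes Q$. We generate this group by generators of $Q$ together with generators of one copy of $L$. The next two lemmas are the observations of Erschler and Cornulier mentioned above.

\begin{lemma}[\cite{d}, \cite{c}]\label{lemma:qi}
An isometry, or a bilipschitz bijection, between finitely generated groups $L$ and $L'$ induces a map of the same kind between $L\wr_K Q$ and $L'\wr_K Q$.
\end{lemma}

\begin{proof}
Normalize the bijection to preserve the identity, and apply it in each coordinate. The distance from $(f,q)$ to $(f',q')$ is the sum of the distances from $f(\kappa)$ to $f'(\kappa)$, plus a term which depends only on $q$, $q'$ and the set where $f$ and $f'$ differ.
\end{proof}

\begin{lemma}[\cite{c}]\label{lemma:wreath}
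Let $L$ and $Q$ be finitely presented. If $Q$ acts $2$-transitively on $K$ with finitely generated point stabilizer $H$, then $L\wr_K Q$ is finitely presented.
\end{lemma}

\begin{proof}
For any $\ep\in Q\setminus H$, it is the quotient of $L*Q$ by the relations $[L,H]=1$ and $[L,L^\ep]=1$.
\end{proof}

The Reidemeister number $R(\ph)$ of an automorphism $\ph$ of $G$ is the number of classes of the relation $a\sim ga\ph(g)^{-1}$. The group $G$ has property $\Rinf$ if $R(\ph)=\infty$ for every $\ph$. Since $R(\ph)$ does not increase on passing to a quotient by an invariant subgroup, $G$ has property $\Rinf$ whenever its quotient by some characteristic subgroup does.

\section{Rings defined by difference equations}\label{sec:rings}

We will define rings by equations whose left sides are differences of very high order. The following lemma says that such an equation cannot be seen on a small set.

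\begin{lemma}\label{lemma:diff}
Let $A$ be free abelian with basis $a_1,a_2,\dots$, and let $I$ be the augmentation ideal of $\Z A$. Let $J$ be the ideal generated by the elements $\sigma_i=(a_i-1)^{d_i}$, where $d_i\geq1$ and $i$ ranges over some of the indices. Then:
\begin{enumerate}
\item $\Z A/J$ is torsion-free, and the $\sigma_i$ form a basis of $J/IJ$.
\item If every $d_i\geq n$, any $n$ distinct elements of $A$ are linearly independent modulo $J$.
\item An element of $J$ supported on $n$ elements of $A$ lies in the ideal generated by the $\sigma_i$ with $d_i<n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\Z A/J$ is a tensor product of free $\Z$-modules, one for each $a_i$. The coefficient of $\sigma_i$ in the Taylor expansion at $1$ vanishes on $IJ$ and on the other $\sigma_j$. This proves (1). In (2) we have $J\subset I^n$. Polynomial functions on $A$ of degree less than $n$ annihilate $I^n$ and take arbitrary values at $n$ points, which gives the independence.

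For (3), write $A=A'\times A''$, where $A'$ is generated by the $a_i$ with $d_i<n$ and $A''$ by the rest of the basis. Then $\Z A/J=\Z A'/J'\otimes\Z A''/J''$. Write the given element as $\sum f_b b$, with $f_b\in\Z A'$ and at most $n$ elements $b\in A''$. By (1) and (2), each $f_b$ lies in $J'$.
\end{proof}

A \emph{system} over a group $S$ begins with finitely many symbols $z$, called \emph{types}. Each type is declared additive or multiplicative. It carries a positive integer \emph{weight} and two subgroups $D_z\leq B_z\leq S$. The \emph{variables} are the symbols $z^g$, one for each coset $D_zg$, and the sets $\{z^{bg}\mid b\in B_z\}$ are the \emph{blocks}. The weight of a finite set of variables is the sum of the weights of its members.

Let $\Omega$ be the ring over $\Q$ of polynomials in the additive variables and Laurent polynomials in the multiplicative ones. The group $S$ acts on $\Omega$. For $f=\sum n_gg$ we write $z\cdot f$ for $\sum n_gz^g$ if $z$ is additive, and for $\prod (z^g)^{n_g}$ if $z$ is multiplicative. Coefficients are rational in the first case and integral in the second. Each type has \emph{rules} of one of two kinds.

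\smallskip
\noindent\emph{Difference types.} Here $B_z=D_z\times A$, where $A$ is free abelian with a possibly empty basis $a_1,a_2,\dots$. For $i$ in an initial set of indices there is a rule
$$z\cdot(a_i-1)^{d_i}=o_i,\qquad o_i\in\Omega.$$
The rule comes with a finite set $F_i$ of variables, each fixed by $B_z$, which includes those occurring in $o_i$. Unless we say otherwise, $F_i$ contains no others. The positive integers $d_i$ are nondecreasing, and are unbounded if there are infinitely many. We require $d_i$ to be at least the weight of $F_1\cup\dots\cup F_i$.

Let $J_z$ be the ideal of Lemma \ref{lemma:diff}. If $f\equiv\sum n_i\sigma_i$ modulo $IJ_z$, the \emph{value} of $f$ is $\sum n_io_i$ or $\prod o_i^{n_i}$, according as $z$ is additive or multiplicative.

\smallskip
\noindent\emph{Linear types.} Here $z$ is additive, and we are given a $\Q B_z$-submodule of $\Q[D_z\backslash B_z]\oplus\Omega$. For each pair $(f,o)$ in it there is a rule $z\cdot f=o$, and we call $o$ a \emph{value} of $f$. Let $J_z$ be the set of those $f$ which have a value.

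\smallskip
The \emph{ring of the system} is the quotient $\RR$ of $\Omega$ by all $S$-translates of the rules. We state the next definition for the block containing $z$, and transport it to the other blocks by $S$.

\begin{definition}
Let $E$ be a finite subset of the block of $z$, and let $J_z(E)$ be the set of elements of $J_z$ supported on $E$. For a difference type, a set $F$ of variables \emph{covers} $E$ if it contains $F_i$ whenever $d_i<|E|$. For a linear type, $F$ covers $E$ if every element of $J_z(E)$ has a value in the variables of $F$. A finite set of variables is \emph{closed} if it covers its intersection with every block.
\end{definition}

Let $F$ be closed. We define a ring $\Lambda(F)$, starting from the subring of $\Omega$ in the variables of $F$. For each intersection $E$ of $F$ with a block we do two things. If the block is multiplicative, we invert the $o_i$ with $d_i<|E|$. We then impose $z\cdot f=o$ for every $f\in J_z(E)$ and every value $o$ of $f$ in the variables of $F$. By Lemma \ref{lemma:diff}(3), each such $f$ has such a value.

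We consider four conditions on a system.
\begin{enumerate}
\item[(A)] The blocks can be partially ordered so that the sets $F_i$ and the values attached to a block involve only lower blocks.
\item[(B)] Every nonempty finite subset of a block is covered by a set of smaller weight.
\item[(C)] Two values of the same element are equal in $\Lambda(F)$, for every closed $F$ containing their variables.
\item[(D)] For multiplicative types, $F_i$ is closed and $o_i\neq0$ in $\Lambda(F_i)$.
\end{enumerate}
Conditions (B) and (C) hold automatically for difference types.

\begin{lemma}\label{lemma:system}
If a system satisfies (A) and (B), every finite set of variables lies in a closed set. If it also satisfies (C) and (D), then $\RR$ is a nonzero integral domain, and $\Lambda(F)\to\RR$ is injective for every closed $F$.
\end{lemma}

\begin{proof}
Start with a finite set, and call all blocks untreated. Among the untreated blocks which meet the set, choose a maximal one, and let $E$ be the intersection. Add a cover of $E$ of smaller weight, lying in lower blocks, and call the chosen block treated. By maximality, a treated block never receives new variables. The total weight in untreated blocks drops at each step, so the process ends with a closed set.

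It follows that $\RR$ is the direct limit of the rings $\Lambda(F)$. Thus it suffices to show that for closed sets $F\subset F'$, the ring $\Lambda(F')$ is a domain containing $\Lambda(F)$. We use induction on the number of blocks meeting $F'$, starting from $\Lambda(\emptyset)=\Q$.

Let $E\subset E'$ be the intersections of $F$ and $F'$ with a maximal such block. The sets $F_0=F\setminus E$ and $F_0'=F'\setminus E'$ are closed, so $\Lambda(F_0)\subset\Lambda(F_0')$ are domains. Suppose that the block is additive. By (C), the values define a linear map $J_z(E')\to\Lambda(F_0')$. Hence $\Lambda(F')$ is a polynomial ring over $\Lambda(F_0')$ on a lift of any basis of $\Q E'/J_z(E')$. The same holds for $F$. Since $\Q E/J_z(E)$ embeds in $\Q E'/J_z(E')$, the claim follows.

Suppose that the block is multiplicative. Each $o_i$ to be inverted is nonzero in $\Lambda(F_0')$, by (D) and the inductive hypothesis applied to $F_i\subset F_0'$. Thus $\Lambda(F')$ is a Laurent polynomial ring over a localization of $\Lambda(F_0')$, graded by the free abelian group $\Z E'/J_z(E')$. This group contains $\Z E/J_z(E)$, and the claim follows again.
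\end{proof}

Note that $\Lambda(F)$ is a finitely generated commutative $\Q$-algebra. Given a finite presentation of such an algebra, equality in it is decidable by means of Gr\"obner bases.

\section{Abels' groups and a generalization}\label{sec:tower}

The group $BS(1,m)$ is an ascending HNN extension of $\Z$. We need an ascending HNN extension whose base gains a wreath product as a direct factor at each step. We build it from the matrix groups introduced by H. Abels \cite{a}.

\begin{theorem}[Strebel; see \cite{sr}]\label{thm:strebel}
Let $R$ be a commutative ring for which the upper triangular subgroup of $SL_2(R)$ is finitely presented. Then so is the group of upper triangular matrices in $GL_4(R)$ whose first and last diagonal entries equal $1$.
\end{theorem}

Let $R_0=\Z[\xi^{\pm1},(1+\xi)^{-1},\zeta^{\pm1},(1+\zeta)^{-1}]$, and let $U\cong\Z^4$ be generated by $\xi$, $1+\xi$, $\zeta$ and $1+\zeta$. The units of $R_0$ are $\pm U$, and $R_0\rtimes U$ is finitely presented by \cite{b2}. By Theorem \ref{thm:strebel}, the group $\Ab$ of upper triangular matrices over $R_0$ with diagonal in $1\times U\times U\times 1$ is finitely presented.

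\begin{theorem}\label{thm:tower}
There is a finitely presented solvable group $S$ with solvable word problem, together with an element $t$ and finitely generated subgroups $P\leq S_0$, for which the groups $S_n=S_0^{t^n}$ and $P_n=P^{t^n}$ have the following properties.
\begin{enumerate}
\item The $S_n$ increase with $n$, and $S=(\bigcup S_n)\rtimes\langle t\rangle$.
\item $P\cong(\Z\wr\Z)^3$, and $P$ centralizes $S_{-1}$.
\item Membership in $\langle P_n\mid n\geq0\rangle$ is decidable.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\pi=\zeta-1$ and $R=R_0[\pi^{-1}]$, and fix an integer $k$ which is large compared with the number of generators of $\Ab$. We work in $GL_4(R)^3$. For $j=1,2$, let $x_j$ be $\mathrm{diag}(\xi^{-k},1,1,1)$ in the $j$-th factor. Let $\tau$ be $\mathrm{diag}(\pi,1,1,1)$ in all three factors. Define
$$G_1=\Ab\rtimes\langle x_1\rangle,\qquad G_2=(\Ab\rtimes\langle x_2\rangle)\times\Ab,\qquad T_n=(G_1\times G_2)^{\tau^n}.$$
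The $T_n$ increase strictly with $n$. Hence $T=\langle T_0,\tau\rangle$ is an ascending HNN extension of $T_0$. It is finitely presented and has derived length at most three. For each $G_j$, fix a symmetric generating list of length $k-1$, with repetitions allowed, which contains $1$, $x_j$ and $x_j^2$.

Let $a_{j,i}$ be the elementary matrix with upper right entry $\xi^i$ in the $j$-th factor. For $j=1,2$, put $A_j=\langle a_{j,i}\mid i\in\Z\rangle$ and $A_j^-=\langle a_{j,i}\mid i<0\rangle$. Conjugation by $x_j$ adds $k$ to the index $i$. Put
$$\theta=a_{3,0},\qquad B=\langle a_{3,1},a_{3,2},a_{3,3}\rangle,\qquad C=A_1A_2B\langle\theta\rangle.$$
Each $C^{\tau^n}$ is normal in $\bigcup T_m$. Let $C_+$ be the product of those with $n>0$.

We define a system over $T$ with four multiplicative difference types of weight one. All the $d_i$ equal $k$, and we write $\gamma=\beta^{\tau^{-1}}$. In the following table, $h$ runs over the generating list of $G_{3-j}$.
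$$
\begin{array}{c|c|c|c}
z & D_z & \text{basis of }A & \text{elements }o_i\\ \hline
\alpha & T_{-1}BC_+ & \text{empty} & \\
\beta & C_+ & a_{3,1},\ a_{3,2},\ a_{3,3} & \alpha,\ \beta_1,\ \beta_2\\
\beta_j\ (j=1,2) & A_j^-A_{3-j}BC_+ & a_{j,0},\dots,a_{j,k-1} & \beta_j^{x_jh},\ \gamma
\end{array}
$$
Each $o_i$ is a single variable fixed by $B_z$, so (D) holds. For (A), order the blocks first by the exponent of $\tau$. Then put type $\beta$ above the other types. Within type $\beta_j$, put larger exponents of $x_j$ lower.

The ring of this system is $\Q N$, where $N$ is the $T$-module generated by the variables subject to the rules. Membership in each $D_z$ and $B_z$ can be decided from the matrix entries and their $\pi$-adic expansions. Thus we can find closed sets by search, and $N$ has solvable word problem by Lemma \ref{lemma:system}.

Adding variables of type $\alpha$ to a closed set $F$ gives a closed set, and adds free Laurent variables to $\Lambda(F)$. Hence the variables of type $\alpha$ are independent in $N$. Moreover, if a monomial in $F$ equals a product of these variables, then only those in $F$ occur. The monomials of $\Lambda(F)$ form a finitely presented abelian group, so we can decide whether this happens and find the product.

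We claim that $N\rtimes T$ is finitely presented. Adjoin generators $\alpha,\beta,\beta_1,\beta_2$ to $T$. Impose the rules, with the factors written in any order, and the following finitely many relations:
\begin{itemize}
\item $\alpha$ commutes with $T_{-1}$ and $B$, and $\gamma$ commutes with $B$ and $\theta$;
\item $\beta_j$ commutes with $B$, with $a_{j,i}$ for $-k\leq i<0$, and with $a_{3-j,i}$ for $0\leq i<k$;
\item $\beta_1$ commutes with $\beta_2$.
\end{itemize}
In the resulting group, let $Y_j$ be generated by the $A_j$-conjugates of $\beta_j$. The rules give $\gamma\in Y_j$ and $Y_j^{x_jh}\leq Y_j$. If $a\in A_1A_2$ commutes with $\beta_j$, then it centralizes $Y_j$, and so $a^{(x_jh)^{-1}}$ commutes with $\beta_j$ as well. Taking $h=1$ and $h=x_{3-j}^{\pm1}$, we find that $A_j^-A_{3-j}$ centralizes $Y_j$. Conjugating $[\beta_1,\beta_2]=1$ by $A_1A_2$ now shows that $Y_1$ and $Y_2$ commute.

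Let $g_1\in G_1$ and $g_2\in G_2$. Our lists contain $x_j^2$ and $1$, so for large $n$ both $g_1^{-1}x_1^n$ and $g_2x_2^n$ are products of exactly $n$ generators. Therefore
$$\gamma^{g_2x_1^nx_2^n}\in Y_1\quad\text{and}\quad\gamma^{g_1^{-1}x_1^nx_2^n}\in Y_2,$$
and it follows that $\gamma$ commutes with $\gamma^{g_1g_2}$.

Let $N_0$ be generated by the $T_0$-conjugates of $\beta$, and put $N_n=N_0^{\tau^n}$. We have just shown that $N_{-1}$ is abelian. The group $N_0$ contains $\alpha$, $\beta_1$, $\beta_2$ and $\gamma$, so the $N_n$ increase to an abelian normal subgroup containing the new generators. Finally, $C$ centralizes $\gamma$ and hence $N_{-1}$, so $C_+$ centralizes $N_0$. Thus each type $z$ commutes with $D_z$, and we have presented $N\rtimes T$.

The subgroup $W=\langle\alpha,\theta\rangle$ of $N_0T_0$ centralizes $N_{-1}T_{-1}$. No nontrivial power of $\theta$ lies in $D_\alpha$, so $W\cong\Z\wr\Z$. We now set
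$$t=\tau^3,\qquad S_0=N_0T_0,\qquad P=W\times W^{\tau^{-1}}\times W^{\tau^{-2}}.$$
The group $S=\langle S_0,t\rangle$ has index three in $N\rtimes T$ and satisfies (1) and (2). An element lies in $\langle P_n\mid n\geq0\rangle$ if and only if its $T$-component is a product of powers of the $\theta^{\tau^n}$ and its $N$-component is a monomial in the $\alpha^{\theta^i\tau^n}$, with $n\geq-2$. This is decidable.
\end{proof}

\section{The group $S$ acts on a field}\label{sec:field}

We fix $S$ as in Theorem \ref{thm:tower}, and do not use the notation of its proof again until Section \ref{sec:rinf}. Put $P_+=\langle P_n\mid n>0\rangle$. Since $P$ has trivial center, the groups $S_{-1},P,P_1,P_2,\dots$ generate their direct product.

Let $\Sigma_0$ be the alphabet consisting of a finite symmetric generating set of $S_{-1}$ which contains $1$, together with four letters $\eta$, $\eta^{-1}$, $+$ and $-$. Words in $\Sigma_0$ will encode equations, and the letter $1$ will serve as padding. For now, let $\LL$ be an arbitrary set of words in $\Sigma_0$, given by an algorithm which enumerates it.

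We begin with Post's encoding of a machine in a monoid \cite{p}. Take two further letters $s$ and $e$. Call a word \emph{live} if it has the form $w$ or $we$ with $w$ a word in $\Sigma_0$, and does not have the form $w1^ne$ with $w\in\LL$.

\begin{lemma}\label{lemma:monoid}
From the algorithm for $\LL$ one can construct a finite alphabet $\Sigma\supset\Sigma_0\cup\{s,e\}$ and a monoid with zero $X$ generated by $\Sigma$. It has finitely many defining relations, each of the form $r=0$ or $r=r'$ with $|r|=|r'|$, and:
\begin{enumerate}
\item $is=0$ for every letter $i$.
\item If $w\in\LL$, then $sw1^ne=0$ for some $n$.
\item If $w$ is live, then $sw\neq0$, and $sw\neq sw'$ for every word $w'\neq w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a deterministic Turing machine confined between a left marker and the right marker $e$. Its cells have two tracks. The first track holds the input and is never changed. The machine begins by passing from left to right, in states which it never enters again, and halts without accepting if it meets a nonblank second track. It then enumerates $\LL$ as far as the space allows, and accepts if it finds that the input is $w1^n$ with $w\in\LL$.

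The letters of $\Sigma$ are the cell contents and the pairs (state, cell content). We identify $\Sigma_0\cup\{e\}$ with cells whose second track is blank, and $s$ with the initial state on the left marker. Each transition gives relations between words of length two. We add the relations in (1), and set every letter with an accepting state equal to zero. Then (2) is clear.

Let $w$ be live. A word obtained from $sw$ by transition relations has one head and the same first track, so it contains no subword $is$. By determinism, its forward run merges with that of $sw$. It therefore contains no accepting state. If it had the form $sw'$ with $w'\neq w$, its run would halt at a nonblank cell during the first pass, which the run of $sw$ does not do. This proves (3).
\end{proof}

Every nonzero $m\in X$ has a length $|m|$, and the word problem in $X$ is solvable.

Let $k=|\Sigma|$ and $d=16k^2$. The first factor of $P$ has a subgroup of index $k$ isomorphic to $\Z^k\wr\Z$. Write it as $A\rtimes\langle x\rangle$, where $A$ is the direct sum of the groups $A_n=A_0^{x^n}$ and $A_0$ has a basis $(a_i)_{i\in\Sigma}$. Put
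$$A^-=\bigoplus_{n<0}A_n,\qquad\sigma_i=(a_i-1)^d,\qquad p_i=\sigma_ix^{-1},\qquad p_{i_1\cdots i_n}=p_{i_1}\cdots p_{i_n}.$$
Let $J\subset I\subset\Q A_0$ be the ideals given by Lemma \ref{lemma:diff}. Bars denote the corresponding objects in the second factor of $P$. Put $\Pi=\langle A,x\rangle\times\langle\bar A,\bar x\rangle$.

Let $Y$ be the $\Q\Pi$-module with one generator $z$, fixed by $A^-\bar A^-$, and the relations
\begin{equation}\label{eq:machine}
zp_i=z\bar p_i\quad(i\in\Sigma),\qquad zp_r=zp_{r'}.
\end{equation}
Here $r=r'$ runs over the defining relations of $X$, and $p_0=0$. The first family gives $zp_{iw}=zp_w\bar p_i$, so the second family may be applied anywhere in a word. Thus $z_m=zp_w$ depends only on the element $m\in X$ represented by $w$. It is also the image of $z$ under a product of the $\bar p_i$. Consequently
\begin{equation}\label{eq:zm}
z_0=0,\qquad z_mp_i=z_{mi},\qquad z_m\bar p_i=z_{im},\qquad z_m\text{ is fixed by }A^-\bar A^-.
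\end{equation}
Let $Y_0$ be the submodule generated by the $z_m$ with $m$ in the ideal $sX$.

\begin{lemma}\label{lemma:module}
\begin{enumerate}
\item $Y$ has a basis in which elements can be effectively expanded, and a decidable subset of this basis spans $Y_0$. We have $z\notin Y_0$. The relations \eqref{eq:zm} with $m\in sX$ present $Y_0$.
\item The intersection of $Y_0$ with the span of $n\geq1$ translates of $z$ lies in the span of elements $z_{m_j}g_j$, where $0\neq m_j\in sX$, $g_j\in\Pi$ and $\sum|m_j|<(d^k+k)n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis $\mathcal B$ of a complement of $J$ in $\Q A_0$, with $1\in\mathcal B$. Then $\Q A_0=\Q\mathcal B\oplus\bigoplus\Q\sigma_i\oplus IJ$. Let $V$ be the $\Q\langle A,x\rangle$-module with one generator $\omega$, subject to the condition that every $\omega p_w$ is fixed by $A^-$. It is a quotient of
$$\bigoplus_{n\in\Z}(\Q A_0\otimes\Q A_1\otimes\cdots)x^n.$$
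The kernel is spanned by the tensors which begin with a string of $\sigma_i$, followed by a factor in the appropriate translate of $IJ$. Hence $V$ has the basis $\omega p_wfg$, where $w$ is a word, $f\in\mathcal B$, and $g$ runs over representatives of the cosets $A^-A_0g$. In particular, $V$ is a free module over the free algebra on $\Sigma$, acting by the endomorphisms $\omega\mapsto\omega p_i$.

The module $Y$ is obtained from $V\otimes\bar V$ by requiring that $\omega p_w\otimes\bar\omega\bar p_{w'}$ depend only on the element $(w')^{\mathrm{rev}}w$ of $X$, and vanish when this element is zero. By freeness, this only identifies or kills basis vectors. Thus $Y$ has the basis $z_mf\bar fg$, where $m\neq0$, $f\in\mathcal B$, $\bar f\in\bar{\mathcal B}$, and $g$ represents a coset of $A^-A_0\bar A^-\bar A_0$ in $\Pi$. The relations \eqref{eq:zm} suffice to expand an element in this basis, and (1) follows.

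For (2), call the span of the basis vectors with a given $m$ and $g$ a \emph{cell}. Let $f\in\Q[A_0\times\bar A_0]$. The component of $z_mfg$ in the cell of $(m,g)$ vanishes if and only if $f$ lies in the ideal generated by $J$ and $\bar J$. Its other components lie in cells with longer $m$.

For $m\neq 0$ and $g\in\Pi$, call the subspace $\Q z_mg$ a \emph{point}, of mass $2^{|m|}$. Call the subspaces $z_m\Q A_0g$ and $z_m\Q\bar A_0g$ \emph{lines}, of mass $4k\cdot2^{|m|}$. We maintain a list of points and lines whose sum contains the intersection in question. We begin with $n$ points of total mass $n$.

Suppose that some member of the list has $m\notin sX$. Choose one with $|m|$ least, and consider all members belonging to the same cell. No other member has a component in this cell, and neither does any element of $Y_0$. We may therefore replace these members by any others which span the part of their sum with zero component in the cell. There are two cases.

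If there are more than $d$ of them, we use the $2k$ lines $z_{mi}\Q\bar A_0xg$ and $z_{im}\Q A_0\bar xg$. These have total mass at most $16k^2\cdot2^{|m|}=d\cdot2^{|m|}$.

If there are at most $d$, write each of them as $\Q z_ma\bar ag$, as $z_m\Q A_0\bar ag$, or as $z_ma\Q\bar A_0g$, where $a\in A_0$ and $\bar a\in\bar A_0$. By Lemma \ref{lemma:diff}(2), the elements $a$ which occur lie in a common complement of $J$, and likewise for the $\bar a$. A combination with zero component in the cell therefore lies in the sum of the spaces $z_mJ\bar ag$ and $z_ma\bar Jg$ coming from the lines. So we discard the points, and replace each line by $k$ points of total mass at most $2k\cdot2^{|m|}$.

In both cases the total mass decreases. We end with a list of mass at most $n$ in which every $m$ lies in $sX$. Since $z_mIJ=0$, each line is spanned by $d^k+k$ translates of $z_m$. As $|m|<2^{|m|}$, this proves (2).
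\end{proof}

We now define a system over $S$. It has two multiplicative types $y,y'$ and three additive types $u,v,z$. We write $\eta=y^{t^{-1}}$, and take
$$D_y=P_+,\qquad D_{y'}=P_+A^-,\qquad D_u=D_v=P_+A^-\bar A,\qquad D_z=P_+A^-\bar A^-.$$
Note that $P$ fixes $\eta$. The type $z$ has weight $d^k+k$, and the others have weight one.

\smallskip
\noindent\emph{The types $y'$, $u$ and $v$.} These are difference types for the basis $(a_i)$ of $A_0$, with all $d_i=d$. We write a rule $v\cdot\sigma_i=o^x$ in the form $v\cdot p_i=o$. For $h\in\Sigma_0\cap S_{-1}$ and $i\in\Sigma_0$, the rules are
\begin{gather}
y'\cdot p_h=y'^h,\qquad y'\cdot p_e=\eta,\label{eq:mult}\\
u\cdot p_i=u,\quad u\cdot p_e=1,\quad v\cdot p_h=v^h,\quad v\cdot p_{\eta^{\pm1}}=\eta^{\pm1}v,\quad v\cdot p_\pm=v\pm u.\label{eq:add}
\end{gather}
For all remaining letters, the right side is $1$ for $y'$ and $0$ for $u$ and $v$.

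The $p_i$ commute with $S_{-1}$ and with multiplication by $\eta$. The rules therefore give $u\cdot p_w=u_w$ and $v\cdot p_w=v_w$, for elements of $\Omega$ defined as follows. If $w$ is a word in $\Sigma_0$ then $u_w=u$ and $u_{we}=1$, and all other $u_w$ are zero. Starting from $v_\emptyset=v$, we put
$$v_{hw}=v_w^h,\qquad v_{\eta^{\pm1}w}=\eta^{\pm1}v_w,\qquad v_{\pm w}=v_w\pm u_w,\qquad v_{iw}=0\quad(i\notin\Sigma_0).$$
Thus $v_w$ involves at most $|w|+1$ variables and is fixed by $A^-\bar A$. It vanishes if $w$ has a letter outside $\Sigma_0$ other than a final $e$.

If $w$ is a word in $\Sigma_0$, then $\rho_w=v_{we}$ is an integral Laurent polynomial in the $\eta^g$ with $g\in S_{-1}$, and $\rho_{w1^n}=\rho_w$. Every such polynomial arises in this way. Indeed, to add a monomial $\pm\mu$ we multiply by $\mu^{-1}$, add $\pm1$, and multiply by $\mu$.

\smallskip
\noindent\emph{The type $z$.} This is a linear type with $B_z=P_+\Pi$. We declare $\sum\lambda_jv_{w_j}^{g_j}$ to be a value of $f$ whenever $zf=\sum\lambda_jz_{sw_j}g_j$ in $Y$. Given the rules for $u$ and $v$, the rules for $z$ are equivalent to \eqref{eq:machine} together with
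\begin{equation}\label{eq:link}
z\cdot p_s=v.
\end{equation}
Condition (B) holds by Lemma \ref{lemma:module}(2).

\smallskip
\noindent\emph{The type $y$.} This is a difference type for a basis $c_1,c_2,\dots$ of the base group of the third factor of $P$. If $g\in\bigcup S_m$, we say that the translate of a type by $t^ng$ has \emph{level} $n$. We call it \emph{old} if $n<0$ and $g$ can be taken in $S_{-1}$. Old variables are fixed by $PP_+$. The sets $F_j$ for $y$ will consist of old variables.

For any such rules, condition (A) holds. The rules for $y$ lower the level. Those for $z$ lead to types $u$ and $v$ or lower the level, and those for $u$ never lead to $v$. A cycle of blocks would therefore stay within one level and one of the types $y',u,v$. Each step then multiplies the exponent on the left by an element of $S_{-1}\times\Pi\times P_+$ in which $x$ has exponent sum one. Since this exponent sum vanishes on $B_{y'}$, $B_u$ and $B_v$, there is no cycle. Note also that the procedure of Lemma \ref{lemma:system} encloses any finite set of old variables in a closed set of old variables.

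We choose the rules $y\cdot(c_j-1)^{d_j}=o_j$ one at a time. We always take $d_j$ larger than $d_{j-1}$ and than the weight of $F_1\cup\dots\cup F_j$. Let $o_1,\dots,o_5$ be the translates of $y,y',u,v,z$ by $t^{-1}$. Then run through all elements $o\in\Omega$ which have integer coefficients and involve only old variables, and treat each as follows.
\begin{enumerate}
\item Search for a set $F$ of old variables which contains those of $o$ and is closed for the rules chosen so far.
\item For each intersection $E$ of $F$ with a block of type $z$, choose a basis of $J_z(E)$, and choose one value in the variables of $F$ for each basis element. Define $\Lambda'(F)$ like $\Lambda(F)$, but using only these values for type $z$.
\item Decide whether $o=0$ in $\Lambda'(F)$. If not, let $o$ be the next $o_j$, with $F_j=F$.
\end{enumerate}
These steps are effective, by Theorem \ref{thm:tower}(3) and Lemma \ref{lemma:module}(1). Since $d_i\geq|F_j|$ for $i\geq j$, the set $F_j$ remains closed, with the same relations, as further rules are added. This completes the definition of the system.

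\smallskip
It remains to choose $\LL$. Let $M$ be the $S$-module, written multiplicatively, with generators $y,y',u,v,z$ and the following finitely many relations: the first five rules for $y$, the rules \eqref{eq:mult}, and the statement that $P$ fixes $\eta$. Let $M_n$ be the subgroup generated by the $S_n$-translates of $y^{t^n}$. By the first five rules, the $M_n$ increase and exhaust $M$.

By an \emph{elementary relation} we mean a rule for $y$, $y'$, $u$ or $v$, or an equation saying that one of the five types is fixed by an element of its subgroup $D$. Each elementary relation may be read as an element of the group ring $\Z M$. Some translate of it by a power of $t$ lies in $\Z M_{-1}$, and so equals $\rho_w$ for a word $w$ which can be found by search. Let $\LL'$ be the set of words obtained in this way.

We have computed an algorithm enumerating $\LL'$ from an algorithm enumerating $\LL$. By Kleene's recursion theorem \cite[Chapter 11]{r}, every computable transformation of algorithms carries some algorithm to one which enumerates the same set. We may therefore assume that $\LL'=\LL$. Let $K$ be the ring of the resulting system.

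\begin{theorem}\label{thm:field}
The ring $K$ is a field of characteristic zero, and the natural map $M\to K^\times$ is surjective.
\end{theorem}

\begin{proof}
We first consider the system obtained by dropping the rules for $z$, so that $z$ becomes a difference type with empty basis. Denote its rings by $\RR^\circ$ and $\Lambda^\circ(F)$. A set which is closed for the full system is closed for this one, and $\Lambda'(F)$ is a quotient of $\Lambda^\circ(F)$. Hence (D) holds. By Lemma \ref{lemma:system}, each $\Lambda^\circ(F)$ embeds in $\RR^\circ$.

All elementary relations hold in $\RR^\circ$. Thus there is an equivariant map $\Z M\to\RR^\circ$, and it kills $\rho_w$ for every $w\in\LL$. It follows that $v_w=0$ in $\RR^\circ$ unless $w$ is live. By Lemma \ref{lemma:monoid}(3), the assignment $z_{sw}\mapsto v_w$ is well defined. It respects the relations \eqref{eq:zm}, so by Lemma \ref{lemma:module}(1) it extends to a module homomorphism $Y_0\to\RR^\circ$.

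Consequently two values of the same $f\in J_z$ are equal in $\RR^\circ$. They are then equal in $\Lambda^\circ(F)$ for every closed $F$ containing their variables. This proves (C) for the full system. It also shows that $\Lambda'(F)=\Lambda(F)$, which proves (D). By Lemma \ref{lemma:system}, $K$ is a nonzero $\Q$-algebra.

Let $\kappa\in K$ be nonzero. After multiplication by a positive integer $n$ and translation by a power of $t$, it is represented by one of the elements $o$ considered above. This element is nonzero in $\Lambda'(F)$, so it is some $o_j$ and lies in the image of $M$. The same argument applies to $n$ itself. Hence $\kappa$ lies in the image of $M$, and in particular is a unit.
\end{proof}

\section{The group $Q$ is finitely presented}\label{sec:fp}

Let $H=M\rtimes S$. This group acts on the additive groups of $\Z M$ and $K$, with $M$ acting by multiplication. Put $Q=K\rtimes H$. Then $Q$ acts on the set $K$, with $H$ as the stabilizer of $0$.

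\begin{theorem}\label{thm:fp}
The groups $H$ and $Q$ are finitely presented and solvable, and $Q$ acts $2$-transitively on the infinite set $K$.
\end{theorem}

\begin{proof}
The group $S$ has derived length at most four, so $Q$ has derived length at most six. By Theorem \ref{thm:field}, $H$ is transitive on $K\setminus\{0\}$.

To present $H$, adjoin the five generators of $M$ to $S$. Impose the defining relations of $M$, with the factors in any order, together with $[\eta,y']=1$. Let $Y'$ be generated by the $P$-conjugates of $y'$. By \eqref{eq:mult}, $Y'$ contains $\eta$ and each $y'^h$. Since $S_{-1}$ commutes with $P$, it normalizes $Y'$. Now $\eta$ commutes with $P$ and with $y'$, so it centralizes $Y'$. Hence the $S_{-1}$-conjugates of $\eta$ commute with one another. By the first five rules for $y$, the normal closure of the new generators is an increasing union of conjugates of the group which they generate. It is therefore abelian, and we have presented $H$.

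We next show that $K$ is a finitely presented $H$-module. The module $\Z M$ is generated by $1$, subject to the condition that $S$ fixes $1$. Its submodules are its $S$-invariant ideals. Let $K'$ be its quotient by the finitely many relations \eqref{eq:machine}, \eqref{eq:add} and \eqref{eq:link}. Let $w\in\LL$, and choose $n$ as in Lemma \ref{lemma:monoid}(2). In $K'$ we have
$$\rho_w=v\cdot p_{w1^ne}=z\cdot p_{sw1^ne}=0.$$
The first equality uses \eqref{eq:add} and the fact that $P$ centralizes $M_{-1}S_{-1}$. The second uses \eqref{eq:link}, and the third uses \eqref{eq:machine}. Since $\LL=\LL'$, all elementary relations hold in $K'$. Every nonzero integer is some $o_j$, so $K'$ is a $\Q$-algebra. All rules of the system therefore hold in $K'$, and we obtain an inverse to the natural map $K'\to K$.

To present $Q$, adjoin to $H$ a generator $\ep$, representing $1\in K$, which commutes with $S$. Write the relations \eqref{eq:machine}, \eqref{eq:add} and \eqref{eq:link} as words in the conjugates of $\ep$, and add the relation $[\ep,\ep^v]=1$. Let $V'$ be generated by the $P$-conjugates of $\ep^v$. By \eqref{eq:add}, $V'$ contains $\ep^u$ and hence $\ep$. It also contains the conjugates of $\ep^v$ by the generators $h$ and $\eta^{\pm1}$ of $M_{-1}S_{-1}$. These generators commute with $P$, so they normalize $V'$.

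Since $\ep$ centralizes $V'$, it commutes with $\ep^\mu$ for every $\mu\in M_{-1}$. Conjugating by powers of $t$, we obtain the same for every $\mu\in M$. The normal closure of $\ep$ is thus abelian, and so is the module $K'=K$. We have presented $Q$.
\end{proof}

\section{Virtual solvability is not a quasi-isometry invariant}

For a finitely presented group $L$, we define $\Gamma(L)=L\wr_K Q$. By Lemma \ref{lemma:wreath} and Theorem \ref{thm:fp}, this group is finitely presented.

\begin{theorem}\label{thm:main}
The finitely presented groups $\Gamma(\Z_{60})$ and $\Gamma(\mathrm{Alt}(5))$ have isomorphic Cayley graphs. The first is solvable, of derived length at most seven. The second is not virtually solvable.
\end{theorem}

\begin{proof}
Take all nontrivial elements of $\Z_{60}$ and of $\mathrm{Alt}(5)$ as generators. These two groups are then isometric, and Lemma \ref{lemma:qi} applies. The group $\Gamma(\Z_{60})$ is an extension of an abelian group by $Q$. The group $\Gamma(\mathrm{Alt}(5))$ contains an infinite direct sum of copies of $\mathrm{Alt}(5)$. A normal subgroup of finite index contains all but finitely many of these copies, and so is not solvable.
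\end{proof}

The same argument shows that no quotient of $\Gamma(\mathrm{Alt}(5))$ by a finite normal subgroup is virtually solvable. The geometry does not bound the derived length either.

\begin{corollary}
The finitely presented solvable group $\Gamma(\Z)$ is quasi-isometric to $\Gamma(\Z\times L)$ for every finite group $L$. In particular, for every $n$ it is quasi-isometric to a finitely presented solvable group all of whose subgroups of finite index have derived length at least $n$.
\end{corollary}

\begin{proof}
There is a bilipschitz bijection from $\Z$ to $\Z\times L$, so Lemma \ref{lemma:qi} applies. Now let $L$ be solvable of derived length $n$. A homomorphism from $\Gamma(\Z\times L)$ to a finite group kills the divisible group $K$, so it agrees on any two copies of $L$. Its kernel then meets their product in a subgroup which projects onto $L$.
\end{proof}

\section{The groups $\Gamma(L)$ have property $\Rinf$}\label{sec:rinf}

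As in \cite{two}, we show that every automorphism preserves a height function.

\begin{theorem}
For every finite group $L$, the group $\Gamma(L)$ has property $\Rinf$.
\end{theorem}

\begin{proof}
We return to the notation of the proof of Theorem \ref{thm:tower}. Put $T'=\langle T_0,t\rangle$, so that $S=N\rtimes T'$. We first show that the kernel of $\Gamma(L)\to T'$ is characteristic.

Consider a finite quotient of $\Gamma(L)$. The divisible group $K$ dies in it. The conjugate subgroups $M_{-1}\leq M_0$ have the same image, so the image of $P$ fixes that of $y$. Hence $\eta=y\cdot(c_1-1)^{d_1}$ dies, and with it all of $M$. In the same way, the image of $B$ fixes that of $\beta$, so $\beta_1$, $\gamma$ and all of $N$ die. The quotient of $\Gamma(L)$ by the normal closure of $K$, $M$ and $N$ is $L^{ab}\times T'$. This group is finitely generated and linear, hence residually finite. It is therefore the quotient of $\Gamma(L)$ by the intersection of all subgroups of finite index. Since $T'$ is torsion-free, $L^{ab}$ is characteristic in it.

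It now suffices to show that $T'$ has property $\Rinf$. Let $\chi:T'\to\Z$ be the exponent of $t$. The unitriangular matrices form the largest nilpotent normal subgroup of $T'$, and the center of this subgroup is $R^3$. An element of $T'$ centralizes a nontrivial element of $R^3$ if and only if it lies in $\ker\chi$. Hence $\chi\ph=\pm\chi$ for every automorphism $\ph$ of $T'$.

Suppose that $\chi\ph=-\chi$. Choose $n$ so that $T_n$ contains $\ph(T_0)$ and $\ph(t)t$. Conjugation by $\ph(t)$ then maps $T_n$ into itself. Thus $T_n$ contains $\bigcup_{j\geq0}\ph(T_0)^{\ph(t)^j}=\ker\chi$, which is impossible because the $T_n$ increase strictly. So $\ph$ induces the identity on $\Z$, and $R(\ph)=\infty$.
\end{proof}

\end{document}
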